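\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tO}{\tilde O}
\newcommand{\hR}{\hat R}

\title{Existence and polylogarithmic time construction of\\ Ramanujan graphs of all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $d\ge3$ there are simple $d$-regular Ramanujan graphs on $N$ vertices, for nearly any prescribed $N$, that are described by $\mathrm{polylog}\,N$ bits and whose neighbors can be computed in $\mathrm{polylog}\,N$ time. A uniformly random description works with probability bounded away from zero. The eigenvalue bound is exactly $2\sqrt{d-1}$ and holds at both ends of the spectrum. For general $d$, the earlier constructions with the exact bound take time polynomial in $N$. The proof adds edges in polylogarithmically many rounds of limited independence, and follows the first four moments of a resolvent on the unmatched half-edges.
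\end{abstract}

\section{Introduction}

A $d$-regular graph is \emph{Ramanujan} if its adjacency eigenvalues, apart from the trivial one, lie in $[-2\sqrt{d-1},2\sqrt{d-1}]$. (In the bipartite case $-d$ also counts as trivial.) Such graphs are now known to exist for every $d$, and they can be built in polynomial time. This paper shows that they can be specified and navigated in time polynomial in the \emph{logarithm} of their size.

\subsection{Motivation}

Many applications of expanders, such as error reduction and random walk generators, use a graph that is far too large to write down. A vertex is a string of $\log N$ bits, and one needs its neighbors in time polynomial in the length of that string. Constructions with this property are called \emph{strongly explicit}.

The arithmetic Ramanujan graphs are strongly explicit, but their degrees are restricted. The methods that reach all degrees either use about $N\log N$ random bits, or make a long sequence of choices that each depend on the whole graph built so far. Neither gives a short description with fast access, even nonuniformly.

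The obstacle is the exactness of the bound. The bound $2\sqrt{d-1}+\epsilon$ is certified by walks of logarithmic length, which limited independence can simulate. The exact bound is decided at the scale $N^{-2/3}$, and hence by walks of length about $N^{1/3}$.

\subsection{Previous work}

Strongly explicit Ramanujan graphs were constructed for $d-1$ prime in \cite{LPS,Mar} and for $d-1$ a prime power in \cite{Mor}. See \cite{KPV} for recent arithmetic towers. Marcus, Spielman and Srivastava \cite{MSS1,MSS4} proved that bipartite Ramanujan graphs exist in all degrees. Cohen \cite{Coh} found them in polynomial time, and Gribinski and Marcus \cite{GM} extended both results to $(d,kd)$-biregular graphs. Ramanujan $2$-lifts of bipartite graphs can now also be found in polynomial time \cite{JSS,Xu}.

In the nonbipartite case, Huang, McKenzie and Yau \cite{HMY2} showed that a random regular graph is Ramanujan with probability about $0.69$. A deterministic polynomial time construction is given in \cite{OAI}.

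Polylogarithmic access has been available in all degrees when the eigenvalue bound is relaxed. Alon \cite{Alon} gave strongly explicit graphs with bound $(2+o_d(1))\sqrt d$. Closest to our result is that of Mohanty, O'Donnell and Paredes \cite{MOP}. They obtain $2\sqrt{d-1}+\epsilon$, with high probability, from a random seed of polylogarithmic length, and call such a construction \emph{probabilistically strongly explicit}.

\subsection{Summary of the results and outline of the proof}

Our main theorem removes the $\epsilon$.

\begin{thm}\label{thm:main}
For every $d\ge3$ there are constants $c,C>0$ and a deterministic algorithm with the following properties. For each large $N_0$ there is an $N\in[N_0,N_0+(\log N_0)^C]$ such that every seed $\sigma$ of $\lceil(\log N_0)^C\rceil$ bits determines a simple $d$-regular graph $G_\sigma$ on $N$ vertices, and:
\begin{itemize}
\item given $N_0$, $\sigma$ and a vertex, the algorithm lists its neighbors in time $(\log N)^{O(1)}$;
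\item for at least a fraction $c$ of the seeds, all eigenvalues of $G_\sigma$ except one copy of $d$ lie in $(-2\sqrt{d-1},2\sqrt{d-1})$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:main}
For every $d\ge3$ and all large $N_0$ there are simple $d$-regular Ramanujan graphs on $(1+o(1))N_0$ vertices, both bipartite and nonbipartite, whose neighbor functions have circuits of size $(\log N_0)^{O(1)}$. They can be output deterministically in space $(\log N_0)^{O(1)}$.
\end{cor}

\begin{rmk}
The constant $c$ is small and the exponents are large. We do not know how to select a good seed deterministically in polylogarithmic time, and we do not treat unbalanced biregular graphs.
\end{rmk}

A partly built graph has unmatched half-edges, or \emph{stubs}. All that matters for completing it is a matrix $R$ indexed by the stubs, which is essentially the resolvent at the edge of the spectrum. We match a small fraction of the remaining stubs in each round. A long walk then uses only a few edges of the current round between visits to the remaining stubs, and its older edges are already summed in $R$. So the new $R$ is very nearly a polynomial of polylogarithmic degree in the new edges, and limited independence suffices (Section~\ref{sec:glue}).

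This needs the entries of $R$ to be small. Section~\ref{sec:start} therefore supplies a starting graph whose stubs are far apart. In Section~\ref{sec:bound} we follow the moments of $R$ through the rounds. They obey a system of differential equations with noise, and the outcome is decided when about $N^{2/3}$ stubs remain. Reweighting the process at that time, at bounded cost, shows that $R$ shrinks towards zero with constant probability.

Several of the tools come from earlier work. Restrictions in rounds of limited independence go back to Ajtai and Wigderson \cite{AW}. Resolvents of graphs with trees attached are central to \cite{BHY,HMY2}. Our path counting follows \cite{Sod,Bor,MOP}, and the interpolation in Section~\ref{sec:start} is the polynomial method of \cite{CGTV}. The reweighting was suggested by the determinantal weights of \cite{JSS}. The theorem of \cite{HMY2} is used only for one graph of polylogarithmic size.

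\subsection{Notations}

We fix $d$ and put
\[
q=d-1,\quad u=q^{-1/2},\quad L=\lceil\log N_0\rceil,\quad \varepsilon=L^{-10},\quad \Lambda=L^{-30},\quad \Theta=N^{10^{-5}}.
\]
\begin{itemize}
\item Constants $c,C$ and those in $O(\cdot)$ depend only on $d$ unless stated otherwise. The symbol $\tO(x)$ means $O(N^{1/1000}x)$.
\item $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ are the operator, Frobenius and trace norms. The vector of diagonal entries of $Y$ is $\diag Y$.
\item For a set $O$ of stubs, $J_O$ is the orthogonal projection onto the indicator of $O$. The matrix $\Pi_O$ projects onto the vectors supported on $O$ with sum zero. Both vanish if $O=\emptyset$.
\item The current number of stubs is $n$, and $\av{Y}=n^{-1}\tr Y$.
\item A \emph{path} is a nonbacktracking walk with at least one edge.
\end{itemize}

\section{Gluing operations and response matrices}\label{sec:glue}

\subsection{Partial graphs}

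A \emph{partial graph} is a graph of maximum degree at most $d$ in which a vertex of degree $d-r$ carries $r$ stubs. Let $A$ be its adjacency matrix and $O$ its set of stubs. Let $T$ send a function on vertices to the corresponding function on stubs. For $\alpha=\pm1$ and $0<\gamma\le u$, put
\[
H_\alpha=2\sqrt q\,I-\alpha A-T^T(\alpha J_O+\gamma\Pi_O)T .
\]
The constant vector $\one$ is an eigenvector, and inverses of $H_\alpha$ are taken on $\one^\perp$.

\begin{defn}
The partial graph is \emph{$\gamma$-admissible} if both $H_\alpha$ are positive definite on $\one^\perp$. Its \emph{responses} are then
\[
R_\alpha=(1-\gamma^2)\,\Pi_OTH_\alpha^{-1}T^T\Pi_O-\gamma\Pi_O .
\]
\end{defn}

Thus $R_\alpha\one=0$ and $R_\alpha\succeq-\gamma\Pi_O$. An admissible graph with no stubs satisfies the spectral conclusion of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:glue}
In a $\gamma$-admissible graph, join the stubs outside $O'\subset O$ by a perfect matching with matrix $S$, and put $E=S+J_{O'}-J_O$. If both $ER_\alpha$ have spectral radius less than $1$, then the new graph is $\gamma$-admissible, with responses $\Pi_{O'}R_\alpha(I-\alpha ER_\alpha)^{-1}\Pi_{O'}$.
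\end{lemma}
\begin{proof}
Let $P=\Pi_O-\Pi_{O'}$, so that $E^2=P$. The new operator is $H'=H-T^T(\alpha E-\gamma P)T$. On the range of $P$ we have
\[
(\alpha E-\gamma P)^{-1}-PTH^{-1}T^TP=\frac{\alpha E-PRP}{1-\gamma^2}.
\]
The matrices $\alpha E-tPRP$ are nonsingular there for $0\le t\le1$. So the displayed matrix has the inertia of $\alpha E$, as does $\alpha E-\gamma P$. Comparing the two Schur complements of the block matrix with diagonal blocks $H$ and $(\alpha E-\gamma P)^{-1}$ and off-diagonal block $T^TP$ gives $H'\succ0$ on $\one^\perp$. Woodbury's identity gives the responses.
\end{proof}

\begin{lemma}\label{lem:shift}
If $0<z<u$, then a $u$-admissible graph with responses $R$ is $\gamma$-admissible for $\gamma=(u-z)/(1-uz)$, with responses $R+z(\Pi_O-R^2)(I+zR)^{-1}$.
\end{lemma}
\begin{proof}
The change adds $(u-\gamma)T^T\Pi_OT$ to $H$. It therefore replaces $\Gamma=(R+u\Pi_O)/(1-u^2)$ by $\Gamma(I+(u-\gamma)\Gamma)^{-1}$. Substitute this in the definition.
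\end{proof}

\subsection{Gluing one random pair}

Let $(i,j)$ be a uniformly random pair of distinct stubs, and let $[Y]$ denote the $2\times2$ submatrix of $Y$ on $i,j$. Put $U=\Pi_O(e_i\ e_j)$ and let $S$ be the $2\times2$ swap. For this gluing, $E=U\tilde SU^T$ and $P=U\tilde IU^T$, where $\tilde S$ and $\tilde I$ are obtained by adding $1/(n-2)$ to every entry of $S$ and $I$. If $R=\Pi_OR\Pi_O$, then
\begin{equation}\label{eq:X}
R(I-\zeta ER)^{-1}=R+RUXU^TR,\qquad X=(I-\zeta\tilde S[R])^{-1}\zeta\tilde S .
\end{equation}
The actual gluing has $\zeta=\alpha$, but we also need complex $|\zeta|\le3$.

\begin{defn}
A complex symmetric matrix $R=\Pi_OR\Pi_O$ with $N^{0.39}\le n\le N$ is \emph{$b$-tame} if
\[
\max|R_{ac}|\le b\Lambda,\quad \max\|Re_a\|^2\le b\Theta,\quad \|\diag R\|^2\le b\Theta^4,\quad \|R\|_F^2\le bn,\quad |\tr R|\le bL\sqrt n .
\]
\end{defn}

Throughout this subsection $R$ is $10$-tame. With $\delta=|R_{ij}|+|R_{ii}R_{jj}|+1/n$, inverting the $2\times2$ matrix gives
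\[
X_{ij}=\zeta+O(\delta),\qquad X_{ii}=\zeta^2R_{jj}+O(|R_{jj}|\delta+1/n).
\]
Here $\E\delta^2=O(1/n)$. Conditionally on $i$, both $\delta^2$ and $|R_{jj}|^2$ have mean $O(\Theta^4/n)$. Consequently
\begin{equation}\label{eq:Xii}
\E(X_{ii}\mid i)=O(Ln^{-1/2}),\qquad \E(|X_{ii}|^2\mid i)=O(\Theta^4/n).
\end{equation}
If the entries of $Y$ sum to zero, then $\E Y_{ij}=-\tr Y/(n^2-n)$. Cauchy--Schwarz and \eqref{eq:Xii} then give
\begin{equation}\label{eq:basic}
|\E\tr X[Y]|\le CL\|Y\|_1n^{-3/2},\qquad
\E|\tr X[Y]|^2\le Cn^{-2}\big(\|Y\|_F^2+\Theta^4\|\diag Y\|^2\big).
\end{equation}

The next lemma gives the evolution of the moments. For a word $v=R_{\alpha_1}\cdots R_{\alpha_r}$, let $v_{st}$ be the cyclic subword from position $s$ to position $t$, inclusive. In particular, $v_{tt}$ has length $r+1$.

\begin{lemma}\label{lem:trace}
Suppose that the responses $R_\pm$ are $10$-tame, and that $\tr R_\pm^4\le\nu^4$ with $1\le\nu\le2\sqrt n$. Let $r\le4$, and assume $\nu^4\ge n$ if $r=4$. Put $f_1=n^{-1/2}$ and $f_r=\nu^{r-2}$ for $r\ge2$. The change $\Delta$ in $\tr v$ satisfies $|\Delta|=\tO(\nu^{r-1})$ and
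\begin{align}
\E\Delta&=2\Big(\sum_{s<t}\alpha_s\alpha_t\av{v_{st}}\av{v_{ts}}+\sum_t\av{R_{\alpha_t}}\av{v_{tt}}-r\av v\Big)
+O(\nu^{r+1}n^{-3/2})+\tO(f_rn^{-1/2}),\label{eq:mean}\\
\E\Delta^2&=O(\nu^{2r+2}n^{-2})+\tO(f_r^2),\label{eq:var}\\
\E\big((R_\beta)_{ij}\Delta\big)&=\frac2n\sum_t\alpha_t\av{R_\beta v_{tt}}+\tO(f_rn^{-1/2}).\label{eq:cov}
\end{align}
If $\tr R_\pm^2\le\nu^2$, one may take $f_2=\nu/\sqrt n$ in \eqref{eq:mean} and \eqref{eq:var}.
\end{lemma}
\begin{proof}
Expand the new trace by replacing $a$ of the letters with $RUXU^TR$ and inserting $-U\tilde IU^T$ in $c$ of the cyclic gaps. Each term of $\Delta$ is the trace of a product of $2\times2$ matrices. It contains $a$ factors $X$ and $a+c$ factors $[v']$, where the subwords $v'$ have total length $r+a$. Write
\[
X=\alpha S+S[R]S+O(\|[R]\|^2+1/n).
\]
Call a factor $[R_\pm]$ \emph{small}. It is $O(\Lambda)$ and has mean square $\tO(1/n)$. For length $|v'|\ge2$ we have $\|[v']\|=\tO(\nu^{|v'|-2})$ and $\|v'\|_F\le\nu^{|v'|}$.

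The \emph{height} of a term is the sum of $|v'|-2$ over its factors that are not small. It is at most $r-1$, which gives the bound on $|\Delta|$. It equals $r-a-2c$ plus the number of small factors among the $[v']$.

The principal terms come from $(a,c)=(1,0),(2,0),(0,1)$. They are
\[
\sum_t\tr\big((\alpha_tS+S[R_{\alpha_t}]S)[v_{tt}]\big)+\sum_{s<t}\alpha_s\alpha_t\tr\big(S[v_{st}]S[v_{ts}]\big)-\sum_{v'}\tr[v'],
\]
where the last sum runs over the $r$ rotations of $v$. We use
\[
\tr(S[Y]S[Y'])=Y_{ii}Y'_{jj}+Y_{jj}Y'_{ii}+Y_{ij}Y'_{ij}+Y_{ji}Y'_{ji}.
\]
The diagonal entries give the main term of \eqref{eq:mean}. By Cauchy--Schwarz, the products of off-diagonal entries give $O(\nu^{r+1}n^{-3/2})$. The mean of $\tr S[v_{tt}]$ and the exclusion of $i=j$ contribute $\tO(\nu^{r-1}/n)$, which is $\tO(f_rn^{-1/2})$.

The other terms fall into three classes.
\begin{itemize}
\item A term with two small factors, or with a correction $O(1/n)$, has mean $\tO(\nu^{r-1}/n)$.
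\item A term with exactly one small factor has height at most $r-2$. Its mean is $\tO(\nu^{r-2}n^{-1/2})$.
\item A term with no small factor has $r\ge a+2c\ge3$. If $r=3$, it has height $0$ and an odd number of swaps, so each of its monomials contains an off-diagonal entry. Its mean is therefore $\tO(\nu^2/n)$. If $r=4$, it has height at most $1$. For $|v'|=3$, Cauchy--Schwarz gives $\E\|[v']\|^2=\tO(\nu^4/n)$, so the mean is $\tO(\nu^2n^{-1/2})$.
\end{itemize}
This proves \eqref{eq:mean}. The same list shows that $\Delta$ differs from $\sum_t\alpha_t\tr S[v_{tt}]$ by $\tO(f_r)$ in $L^2$, and this gives \eqref{eq:var} and \eqref{eq:cov}. For the last assertion, use also $\E\|[v']\|^2=\tO(\nu^2/n)$ for $|v'|=2$.
\end{proof}

The row norms $\rho_a=\|Re_a\|^2$ need a separate estimate.

\begin{lemma}\label{lem:rows}
Let $R$ be a $10$-tame response with $\av{R^2}\le1$ and $\|R\|\le\omega\sqrt n$, where $\omega\le2$. Suppose $\max\rho_a\le\varrho$, where $L^{10}\le\varrho\le\Theta$. Then every surviving row has new squared norm at most $\rho_a+\Delta_a$, where $|\Delta_a|\le C\Lambda\varrho$ and
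\[
\E\Delta_a\le \frac{C}{n}\big(L(\omega+\Lambda)\rho_a+\sqrt\varrho\big),\qquad
\E\Delta_a^2\le \frac{C\varrho}{n}\big((\omega+\Lambda)\rho_a+\sqrt\varrho\big).
\]
\end{lemma}
\begin{proof}
Put $x=Re_a$, $\tilde x=(x_i,x_j)^T$ and $z=RUX\tilde x$. We have $\Pi_{O'}e_a=\Pi_Oe_a+U(1,1)^T/(n-2)$ for $a\in O'$. So we may take
\[
\Delta_a=2x^Tz+\|z\|^2-\|P(x+z)\|^2+C\sqrt\varrho\,(\sqrt{\rho_i}+\sqrt{\rho_j})/n .
\]
The first term is covered by \eqref{eq:basic} with $Y=x(Rx)^T$, since $\|Rx\|\le\omega\sqrt{n\rho_a}$ and the entries of $Rx$ are at most $\varrho$.

Next, $\|z\|^2=\tilde x^TX[R^2]X\tilde x$. Its main part is $(1+O(\Lambda))(x_i^2\rho_j+x_j^2\rho_i)$. The cross term has mean at most $C\E|x_ix_j(R^2)_{ij}|\le C\omega\rho_a/n$. By \eqref{eq:Xii}, the terms containing $X_{ii}$ or $X_{jj}$ have mean $O(\Lambda\rho_a/n)$. Hence
\[
\E\|z\|^2\le2\big(\av{R^2}+C\omega+C\Lambda\big)\rho_a/n .
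\]
Also $\|P(x+z)\|^2=(1+O(\Lambda))\|\tilde x\|^2$, and $\E\|\tilde x\|^2=2\rho_a/n$. This proves the bound on the mean. Both of these terms are at most $C\Lambda^2\varrho$, which bounds their second moments.
\end{proof}

\subsection{Rounds with limited independence}

A \emph{round} on $n$ stubs takes a permutation $\pi$ of them and glues $\pi(2t-1)$ to $\pi(2t)$ for $t\le h=\lfloor\varepsilon n/2\rfloor$. Let $\Pi_t$ and $E_t$ be the matrices of Lemma~\ref{lem:glue} for the first $t$ pairs. Put
\[
\hR_t=R(I-\zeta E_tR)^{-1},\qquad R_t=\Pi_t\hR_t\Pi_t .
\]
In this subsection the subscript records the step, and the sign is suppressed. By \eqref{eq:X}, with $X$ formed from $R_t$,
\[
\hR_{t+1}-\hR_t=(Be_i\ \ Be_j)\,X\,(Be_i\ \ Be_j)^T,\qquad B=\hR_t\Pi_t .
\]

\begin{lemma}\label{lem:stable}
Let $R$ be $1$-tame, with $n\ge N^{0.4}$, and let $\pi$ be uniform. With probability at least $1-e^{-L^6}$, the following hold for all $t\le h$. We have $\|(E_tR)^s\|\le N^23^{-s}$ for all $s$. For $\zeta=\pm1$, the matrix $R_t$ is $10$-tame, and
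\[
\max|(\hR_t-R)_{ac}|\le CL^7\Lambda^2,\qquad \|\diag(\hR_t-R)\|^2\le\Lambda\Theta^4 .
\]
\end{lemma}
\begin{proof}
Fix $|\zeta|\le3$. Stop when one of the five quantities in the table below exceeds its bound. Before that time, the entries of $B$ and $R_t$ differ from those of $\hR_t$ by $O(\sqrt{\Theta/n})$, and $R_t$ is $10$-tame. The increments satisfy the following estimates, up to constants.
\[
\begin{array}{c|c|c|c|c}
\text{quantity}&\text{bound}&\text{increment}&\text{mean}&\text{mean square}\\ \hline
(\hR_t-R)_{ac}&CL^7\Lambda^2&\Lambda^2&L\Theta n^{-3/2}&\Theta^6/n^2\\
\|\hR_te_a\|^2&2\Theta&\Lambda\Theta&L\Theta/n&\Theta^2/n\\
\|\diag(\hR_t-R)\|^2&\Lambda\Theta^4&\Theta^{5/2}&\Lambda^2\Theta^4/n&\Lambda^3\Theta^8/n\\
\|\hR_t\|_F^2&2n&\Theta\sqrt n&L&n\\
\tr R_t&2L\sqrt n&\Theta&Ln^{-1/2}&1
\end{array}
\]
To verify them, let $x_a=B^Te_a$ and apply \eqref{eq:basic} to the parts linear in $X$. The relevant matrices $Y$ are, in order,
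\[
x_ax_c^T,\qquad x_a\big(B^T\overline{\hR_t}e_a\big)^T,\qquad x_ax_a^T,\qquad B^T\overline{\hR_t}B,\qquad R_t^2 .
\]
Use $\|\hR_t\|\le\|\hR_t\|_F\le\sqrt{2n}$ throughout. In the third line, the vector of diagonal increments has mean of norm $O(L\Theta/n)$. Its mean square is $O(\Lambda^2\Theta^4/n)$, because $\sum_{a,i}|B_{ai}|^4\le C\Lambda^2n$. The quadratic parts in the second and fourth lines have means $O(\Theta/n)$ and $O(1)$, by \eqref{eq:Xii}. The remaining terms in the last line are $-\tr[R_t]+O(\|[R_t]\|^2+1/n)$.

There are at most $\varepsilon n$ steps. Freedman's inequality (Theorem~\ref{thm:freed}) shows that a bound is exceeded with probability at most $N^3e^{-L^7}$. Take a union bound over an $N^{-3}$-net of the disk that includes $\pm1$.

On the net, $(I-\zeta E_tR)^{-1}=I+\zeta E_t\hR_t$ has norm $O(\sqrt n)$. By the resolvent identity it exists and has norm $O(\sqrt n)$ on the whole disk. Cauchy's estimate completes the proof.
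\end{proof}

A random permutation is \emph{$(k,\delta)$-uniform} if the images of any $k$ points are within total variation distance $\delta$ of their law under a uniform permutation. A round is \emph{pseudorandom} if $\pi$ is $(L^5,e^{-L^6})$-uniform.

A \emph{statistic} is a polynomial $F$ of degree $O(L)$, with coefficients of total size $N^{O(L)}$. Its variables are the indicators of the events $\pi(a)=c$ and the entries of $\hR_t$ and $R_t$, for both signs. Its \emph{truncation} $F^\circ$ is obtained by replacing each $\hR_t$ with $\sum_{s<L^3}R(\alpha E_tR)^s$.

\begin{prop}\label{prop:transfer}
Suppose that both responses are $1$-tame and $n\ge N^{0.4}$.
\begin{enumerate}
\item[(a)] For uniform $\pi$, let $\mathcal G$ be an event of probability $1-N^{O(1)}e^{-L^6}$ on which Lemma~\ref{lem:stable} holds for both signs. Then the mean of $F^\circ$ in a pseudorandom round is $\E_{\rm unif}(F\one_{\mathcal G})+O(N^{-30})$.
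\item[(b)] With probability $1-O(N^{-10})$, a pseudorandom round preserves admissibility, and $F=F^\circ+O(N^{-30})$ for all statistics involving only the final step. Moreover, the largest entry of each response grows by at most $CL^7\Lambda^2$, and $\|\diag R\|$ grows by at most $C\Lambda^{1/2}\Theta^2$.
\end{enumerate}
\end{prop}
\begin{proof}
The entries of $E_t$ and $\Pi_t$ are quadratic in the indicators. So $F^\circ$ has degree $O(L^4)$ in them, and coefficients of total size $e^{O(L^5)}$. Its two means therefore agree up to $e^{-L^6/2}$, and the complement of $\mathcal G$ contributes at most that much. On $\mathcal G$, the truncation error is $N^{O(L)}3^{-L^3}$. This proves (a).

The same argument applies to $\|(E_hR)^{L^3}\|_F^2$. Markov's inequality then gives $\|(E_hR)^{L^3}\|\le2^{-L^3}$ with the required probability. Hence Lemma~\ref{lem:glue} applies. Since
\[
\hR_h-\hR_h^\circ=\hR_h(\alpha E_hR)^{L^3},
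\]
and $\|\hR_h^\circ\|\le N^{10}$ by (a) and Markov's inequality, the truncation is accurate. The last two bounds follow from (a) applied to the $20L$-th moments of the two quantities in Lemma~\ref{lem:stable}.
\end{proof}

\section{The starting graph}\label{sec:start}

Let $M=2L^{C_1}$ and $M_2=M^{C_2}$, where $C_1,C_2$ are large integers depending on $d$. Let $M_3=\lceil N_0/(MM_2)\rceil$ and $N=MM_2M_3$. We build four graphs.
\begin{itemize}
\item $G_0$ is a uniformly random simple $d$-regular graph on $M$ vertices.
\item $G_1$ is $G_0$ with a uniformly random edge $xy$ removed. It has two stubs.
\item $G_2$ is a uniformly random lift of $G_1$ of degree $M_2$.
\item $G_3$ is a lift of $G_2$ of degree $M_3$. Its edge permutations are independent and $(M^6,e^{-M^8})$-uniform.
\end{itemize}
The graph $G_3$ has $n_0=2N/M$ stubs, which lie on distinct, pairwise nonadjacent vertices.

\begin{prop}\label{prop:start}
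With probability at least $c$, the graph $G_3$ is $u$-admissible, and there is a $\kappa_0\in[1/2,M^C]$ such that for both signs:
\begin{enumerate}
\item[(i)] $\max|R_{ac}|\le\Lambda/4$ and $\|R\|\le M^C$;
\item[(ii)] $|\tr R|+\|\diag R\|^2+\|\diag(R^2-I)\|^2\le M^C$;
\item[(iii)] $\av{R_\alpha^3}=\kappa_0+O(M^CN^{-1/2})$ and $|\av{R_\alpha^2R_{-\alpha}}|\le\kappa_0+O(M^CN^{-1/2})$.
\end{enumerate}
\end{prop}
\begin{proof}
We take $\gamma=u$ throughout.

\emph{Step 1: the graph $G_1$.} By Theorem~\ref{thm:hmy}, with probability at least $1/2$ the nontrivial eigenvalues $\lambda_i$ of $G_0$ are rigid and satisfy $|\lambda_i|\le2\sqrt q-M^{-0.7}$. With $f=(e_x-e_y)/\sqrt2$, we have
\[
H_\alpha(G_1)=H_\alpha(G_0)-(\alpha+u)ff^T .
\]
For $\alpha=-1$ this increases $H$. For $\alpha=1$, the mean of $f^TH(G_0)^{-1}f$ over the edges is
\[
\frac1{dM}\sum_{i\ge2}\frac{d-\lambda_i}{2\sqrt q-\lambda_i}=\frac{u}{1+u}+o(1).
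\]
Indeed, the first $M^{0.1}$ terms contribute $o(1)$, and rigidity turns the rest into the Kesten--McKay integral. Since $u/(1+u)<1/2$, a positive fraction of the edges have $f^TH(G_0)^{-1}f\le1/2$. For these edges, $H_\alpha(G_1)\succeq cM^{-0.7}$ on $\one^\perp$.

We may also assume that the ball of radius $g=\lfloor\frac14\log_dM\rfloor$ around $xy$ is a tree, since this fails with probability $o(1)$. Then every path between vertices carrying stubs has length at least $g$.

Put $\eta=M^{-3}$. The nonbacktracking walk on $G_0$ is irreducible and doubly stochastic on $dM$ states. It therefore returns from a state to any given predecessor in mean time at most $qdM$, and all its mean hitting times are at most $q(dM)^2$. It follows that the number of paths of length $\ell$ from any vertex of $G_1$, or of a lift of $G_1$, is
\begin{equation}\label{eq:kill}
O\big(q^\ell(1-\eta)^\ell\big).
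\end{equation}

\emph{Step 2: the graph $G_2$.} Functions on a lift split into those pulled back from the base and the \emph{new} ones, which sum to zero on each fiber. The operators $H$ and $R$ respect this splitting. On new functions, $H_\alpha=2\sqrt q-\alpha A-uT^TT$.

Let $A_\ell$ count the paths of length $\ell$, with $A_0=I$. As formal power series,
\begin{equation}\label{eq:series}
\big(I-tA+t^2(qI-T^TT)\big)\sum_{\ell\ge0}t^\ell A_\ell=(1-t^2)I .
\end{equation}
At $t=\alpha u$ the first factor is $uH_\alpha$. So if the series converges in norm for $|t|\le u$, then $H_\alpha\succ0$ by continuity.

On the universal cover of $G_1$, orient the edges towards an end and split $A_\ell$ according to the number of upward steps. The Schur test and \eqref{eq:kill} give $\|u^\ell A_\ell\|\le C(\ell+1)(1-\eta)^{\ell/2}$. Thus $H_\alpha\succeq c\eta^2$ on the universal cover. By Theorem~\ref{thm:cgtv}, the same holds with a smaller $c$ on the new functions of $G_2$, with probability $1-o(1)$. Hence $G_2$ is admissible and its responses have norm at most $M^C$. We now fix a $G_2$ that also satisfies the conclusions of Lemma~\ref{lem:paths}.

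\emph{Step 3: convergence and entries.} Suppose first that the edge permutations of the last lift are uniform. A path $p$ of $G_2$ acts on the new functions by $\sigma(p)-J$, where $\sigma(p)$ is its permutation matrix and $J$ is the averaging matrix on a fiber. This is the product of the centered matrices of its edges, and its entries lie in $[-1,1]$. A product of such entries has mean zero unless the tuple of paths is \emph{doubled}, meaning that no edge is traversed exactly once. Thus Lemma~\ref{lem:paths} bounds all the moments below.

Let $\mathcal B$ be the nonbacktracking matrix on new functions of directed edges. For $\ell\le M^4$ we get $\E\|u^\ell\mathcal B^{\ell-1}\|_F^2\le NM^C(1-\eta)^\ell$. With probability $1-o(1)$, all these norms are therefore at most $N^2$, and the last is at most $e^{-M/4}$. By submultiplicativity, \eqref{eq:series} converges on new functions, and the terms with $\ell>M^4$ total at most $e^{-M/5}$. So $G_3$ is admissible. Up to this negligible error, the new part of its response is
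\[
R^{\rm new}_\alpha=\sum_{|p|\le M^4}\alpha^{|p|}u^{|p|+1}\big(\sigma(p)-J\big).
\]
Each path $p$ here joins two stubs of $G_2$ and contributes to the corresponding block.

Lemma~\ref{lem:paths} gives
\[
\E\sum_{a,c}|R^{\rm new}_{ac}|^{2L}\le N^2M^C(Cu^{g/4})^{2L},\qquad \E\tr(R^{\rm new})^{2L}\le NM^{CL}.
\]
The pulled back part of $R$ has norm and rank at most $M^C$, and entries at most $M^C/N$. This proves (i) for large $C_1$.

\emph{Step 4: traces.} Let $v$ be a word of length at most $3$ in $R^{\rm new}_\pm$. Its diagonal entry at a stub $a$ is a sum over closed chains of paths in $G_2$. Let $t_v(a)$ be the sum of the coefficients of the null-homotopic chains. Such chains are doubled, so $|t_v(a)|\le M^C$. For a uniform lift of any degree $m$, consider
\[
F(m)=\E\,\mathrm{avg}_a\,(v_{aa}-t_v(a))^2\qquad\text{or}\qquad F(m)=\E\av{R^{\rm new}}^2 .
\]
By Lemma~\ref{lem:paths}, $F(m)\le M^C$ for every $m$.

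Expand $F$ into probabilities that one or two random sheets are fixed by given words in the permutations. Classify these events by the labeled graph traced out on the sheets. A graph with $V$ vertices, and $E_e$ edges of label $e$, contributes $(m)_V/\prod_e(m)_{E_e}$, divided by $m$ or $m^2$. Here $(m)_V$ is the falling factorial. Hence, for some $Q\le M^C$ and all $m\ge4Q^2$, we have $F(m)=P(1/m)/D(1/m)$, where
\[
D(t)=\prod_{i<M^6}(1-it)^{|E(G_2)|}
\]
and $P$ is a polynomial of degree at most $Q$. Also $D\in[1/2,1]$ on $[0,1/(4Q^2)]$.

The points $1/m$ have gaps at most $1/(16Q^4)$ in this interval. Markov's inequality for polynomials therefore bounds $P$ by $2M^C$ on the whole interval. It then bounds $P'$ and $P''$ by a power of $M$ as well.

A nontrivial word that fixes a sheet traces a graph containing a cycle. So $F(m)\to0$ in the first case, and $F(m)=O(m^{-2})$ in the second. Taylor's formula now gives $F(M_3)\le M^C/N$ and $F(M_3)\le M^C/N^2$, respectively.

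It remains to identify $t_v$. For $v=R$ it is zero. For $v=R^2$ it is the probability that a nonbacktracking walk entering at $a$ leaves by a stub within $M^4$ steps, which is $1-O(e^{-M})$. A null-homotopic chain has even length, so the average $\kappa_0$ of $t_v$ for $v=R_\alpha^3$ does not depend on $\alpha$. It is a sum of positive terms, and mixed words give the same sum with signs. Markov's inequality now proves (ii) and (iii). Finally, $\av{(R+u\Pi_O)(R-\Pi_O/u)^2}\ge0$ gives $\kappa_0\ge1/u-u-o(1)>1/2$.

Every expectation in Steps 3 and 4 is that of a polynomial in the permutation entries, of degree at most $M^6$ and with coefficients of total size $N^{O(M^6)}$. So the estimates also hold for $(M^6,e^{-M^8})$-uniform permutations.
\end{proof}

\section{Ramanujan bound}\label{sec:bound}

Starting from $G_3$, perform independent pseudorandom rounds until $n\le N^{0.4}$. Then match all remaining stubs in consecutive pairs, using one more such permutation.

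\begin{prop}\label{prop:bound}
If $G_3$ satisfies Proposition~\ref{prop:start}, then the final graph is admissible with probability at least $c$.
\end{prop}

We choose constants in the following order: a small $b_0$; then $w_*=100/b_0$; then a small $\delta\le w_*^{-2}/2$ and a large $A_0$; and finally a large $K$. Put
\[
\tau=\log\frac{n_0}{n},\qquad w_0=K\Big(\frac{\kappa_0^2}{n_0}\Big)^{1/3},\qquad w=w_0e^\tau,\qquad \kappa=\kappa_0e^\tau,\qquad s=\frac1{1+w}.
\]
Then $w_0=N^{-1/3+o(1)}$ and $n/\kappa^2=(K/w)^3$. Gluing one pair advances $\tau$ by about $2/n$. The \emph{drift} and \emph{variance rate} of a quantity are the conditional mean and mean square of its increment under a uniform pair, multiplied by $n/2$.

Write $a_r=\av{R_\alpha^r}$. Apply Lemma~\ref{lem:shift} with $z=w_0/(2\kappa_0)$, and use the resulting $\gamma$ from now on. Expanding in $z$ and using Proposition~\ref{prop:start}, the new responses satisfy
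\begin{equation}\label{eq:init}
a_1=\big(\tfrac14+o(1)\big)\frac{w_0^2}{\kappa_0},\quad a_2=1-(1+o(1))w_0,\quad a_3=\kappa_0+o(1),\quad |\av{R_\alpha^2R_{-\alpha}}|\le\kappa_0+o(1).
\end{equation}
Their entries are at most $\Lambda/2$, and $\|R\|+\|\diag R\|\le M^C$.

The first stage of the argument ends with the first round after which $w\ge w_*$. We denote the number of stubs at that time by $n_*=N^{2/3+o(1)}$. The second stage consists of the remaining rounds. In each stage we define a parameter $\nu$ and a potential $\Phi$. The condition $\Phi\le2$ will imply
\begin{equation}\label{eq:implies}
a_2\le1,\qquad |\tr R|\le L\sqrt n,\qquad \tr R^4\le\nu^4 .
\end{equation}
Moreover, $\omega=\nu/\sqrt n$ will satisfy $\omega\le1$ and $\int\omega\,d\tau\le C\sqrt{b_0}$.

\subsection{Keeping the responses tame}

Let $\varrho=M^C\exp\big(C_3L\int_0^\tau(\omega+\Lambda)\big)$, where the initial value exceeds $L^{10}$ and $4\max\rho_a$. For large $C_3$ and then small $b_0$, we have $\varrho\le\Theta$ throughout. Put
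\[
\Psi=\sum_{\alpha}\sum_{a\in O}\Big(\frac14+\frac{\rho_a}{\varrho}\Big)^{20L}.
\]
Initially $\Psi\le N^{-12}$. If $\Psi\le1$, then $\max\rho_a\le3\varrho/4$.

Call the state after a round \emph{live} if all rounds so far satisfied Proposition~\ref{prop:transfer}(b) and ended with $\Phi\le1$ and $\Psi\le1$. There are $O(L^{11})$ rounds. Summing the increments in Proposition~\ref{prop:transfer}(b) and using \eqref{eq:implies}, we see that live states are $1$-tame.

Consider a uniform round from a live state. We will see that each coordinate of $\Phi$ has bounded drift and variance rate, and increments at most $N^{-1/100}$. By Freedman's inequality and Lemma~\ref{lem:rows}, the bounds $\Phi\le2$ and $\max\rho_a\le\varrho$ then persist throughout the round, outside probability $e^{-L^6}$. We include this in the event $\mathcal G$ of Proposition~\ref{prop:transfer}. All one-step calculations below are for the process stopped when one of these bounds, or a bound of Lemma~\ref{lem:stable}, fails.

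Since $L\Lambda=o(1)$, a second order Taylor expansion and Lemma~\ref{lem:rows} show that one step multiplies the mean of the $a$-th term of $\Psi$ by at most
\[
1+\frac{CL^2}{n}\Big((\omega+\Lambda)\frac{\rho_a}{\varrho}+\varrho^{-1/2}\Big).
\]
The growth of $\varrho$ cancels the part proportional to $\rho_a$ when $C_3$ is large. The other part sums to $o(1)$ over all steps. The final value of $\Psi$ is a statistic, so Proposition~\ref{prop:transfer} transfers this estimate to pseudorandom rounds. By the maximal inequality,
\begin{equation}\label{eq:psi}
\mathbb P\big(\text{some round from a live state violates \ref{prop:transfer}(b) or ends with }\Psi>1\big)\le N^{-9}.
\end{equation}

\subsection{Passing the critical scale}

Constants in this subsection may depend on $w_*$. The \emph{window} is the range $K^{-10}\le w\le eK^{-10}$, which has length $1$ in $\tau$. Let $\mu=10$ before the window and $\mu=K^{-2}$ after it. Within the window, let $\mu$ decay exponentially in $\tau$, at rate $\lambda=\log(10K^2)$. Put $\beta=10e^{-\tau/2}+1/10$ and $\nu^4=2A_0n\kappa^2w^{-1/10}$. For each sign define
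\[
Y_1=\frac{\kappa a_1}{\mu w^2},\quad Y_2=\frac{a_2-s}{\delta w},\quad Y_3=10\Big(\frac{a_3}{\kappa s^3}-1\Big),\quad
Y_4=\frac{a_4w^{1/10}}{A_0\kappa^2},\quad Y_5=\frac{\av{R_\alpha^2R_{-\alpha}}}{\kappa\beta}.
\]
Let $\Phi$ be the sum of the squares of these ten numbers. By \eqref{eq:init}, initially $\Phi<1/10$. The bound $\Phi\le2$ implies \eqref{eq:implies}, and $\omega=O(A_0^{1/4}K^{-3/4}w^{0.725})$.

Within the window we weight each step by $1-\xi$, where
\[
\xi=\frac{2\lambda}{\kappa}\sum_{\alpha=\pm1}\alpha\,(\tr R_\alpha)\,(R_\alpha)_{ij}.
\]
Elsewhere we put $\xi=0$. The coefficients $2\lambda\kappa^{-1}\tr R_\alpha$ are $O(\lambda K^3/w)$, which is bounded in the window. Hence, with constants depending on $K$,
\begin{equation}\label{eq:xi}
|\xi|=O(\Lambda),\qquad \E\xi=O(Ln^{-3/2}),\qquad \E\xi^2=O(1/n).
\end{equation}

\begin{lemma}\label{lem:phi}
While $\Phi\le2$ and the responses are $10$-tame, $\E\big((1-\xi)\Delta\Phi\big)$ is bounded above by deterministic numbers whose sum over the first stage is at most $1/10$.
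\end{lemma}
\begin{proof}
Let $\chi=\av{R_+R_-}$. Since $R_\pm+\gamma\Pi_O\succeq0$ and $\gamma^2\le1/2$, we have $\chi\ge-1/2-o(1)$. We first set aside the error terms in \eqref{eq:mean}, and also its terms $a_1\av{v_{tt}}$ for $r\ge2$. What remains gives the following drifts, where primes denote derivatives in $\tau$:
\begin{align*}
Y_1&:\ (a_2-1-\mu'/\mu)Y_1, & Y_2&:\ (a_2+s-2)Y_2,\\
Y_3&:\ 3(a_2-s)(10+Y_3), & Y_4&:\ (4a_2-4.9)Y_4+2a_3^2w^{1/10}/(A_0\kappa^2),\\
Y_5&:\ (a_2-2\chi-3-\beta'/\beta)Y_5.
\end{align*}
The coefficients of $Y_2$, $Y_4$ and $Y_5$ are nonpositive, because $a_2\le1$ and $-\beta'/\beta\le1/2$. The coefficient of $Y_1$ is nonpositive outside the window and at most $\lambda$ inside it.

By \eqref{eq:cov}, the weight adds
\[
-2\lambda\,\frac{a_3}{\kappa}\,Y_1^{\alpha}+2\lambda\,\frac{\av{R_\alpha^2R_{-\alpha}}}{\kappa}\,Y_1^{-\alpha}
\]
to the drift of $Y_1^\alpha$. In the window, $a_3/\kappa\ge0.8$ and $|\av{R_\alpha^2R_{-\alpha}}|/\kappa\le0.2$. So the weight more than cancels the effect of the coefficient $\lambda$ on $(Y_1^+)^2+(Y_1^-)^2$. The terms considered so far thus contribute at most $C(\delta w+w^{1/10}/A_0)$ to the drift of $\Phi$.

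The other contributions are listed below, up to constants that depend on $w_*,\delta,A_0$ but not on $K$. They follow by substituting $n/\kappa^2=(K/w)^3$ and $|a_1|\le2\mu w^2/\kappa$, and using $|\tr v|\le\nu^{|v|}$ for $|v|\ge4$ and $|a_3|\le2\kappa$.
\[
\begin{array}{c|c|c|c}
&O\text{-term of \eqref{eq:mean}}&a_1\av{v_{tt}}&\text{weight (window only)}\\ \hline
Y_1&\mu^{-1}K^{-3}w^{0.95}&&\\
Y_2&K^{-9/4}w^{1.175}&\mu w&\lambda w^{0.9}\\
Y_3,Y_5&K^{-3/2}w^{1.4}&\mu w^{1.9}&\lambda K^{3/4}w^{1.125}\\
Y_4&K^{-3/4}w^{0.725}&\mu K^{3/4}w^{1.225}&\lambda K^{3/2}w^{0.45}
\end{array}
\]
By \eqref{eq:var}, each variance rate is bounded by the square of the first entry in its row, apart from the $\tO$-term. We have $\mu\ge K^{-2}$ always, and $\mu=K^{-2}$ unless $w\le eK^{-10}$. So every entry is $O(K^{-1/2}w^{1/10})$.

The $\tO$-terms contribute, in the four rows, $N^{1/1000}$ times
\[
\frac{\kappa}{\mu nw^2},\qquad \frac1{\sqrt n\,w},\qquad \frac\omega\kappa,\qquad \frac{\sqrt n}{\nu^2}
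\]
to the drift, and at most the squares of these to the variance rate. All of them are $O(N^{-1/100})$. The same bound holds for the increments of the $Y$'s, and for the error from discretizing $\tau$. Finally, $d\tau=dw/w$ and $w\le2w_*$, so the total is
\[
C(\delta+1/A_0)+O(K^{-1/2})+o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:stage1}
The state at the end of the first stage is live with probability at least $c$.
\end{lemma}
\begin{proof}
Consider a uniform round from a live state, and let $Z_t=1-\sum_{t'\le t}\xi_{t'}$. By \eqref{eq:xi} and Freedman's inequality, we may include $|Z_t-1|=o(1)$ in the event $\mathcal G$. In one step,
\[
\E\,\Delta\big(Z(1-\Phi)\big)=-\E\big((1-\xi)\Delta\Phi\big)-(Z-1)\E\Delta\Phi-(1-\Phi)\E\xi .
\]
The last two terms vanish in rounds that miss the window, and they total $o(1)$ over the others. So at the end of round $k$,
\begin{equation}\label{eq:round}
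\E Z(1-\Phi_{k+1})\ge1-\Phi_k-\epsilon_k,\qquad \E Z=1+O(N^{-1/4}),\qquad \E Z^2\le1+\epsilon_k'.
\end{equation}
Here $\sum\epsilon_k\le1/10+o(1)$ by Lemma~\ref{lem:phi}, and $\sum\epsilon'_k\le C(K)$ by \eqref{eq:xi}.

The quantities in \eqref{eq:round} are statistics, and so are their squares. By Proposition~\ref{prop:transfer}(a), the same estimates hold for their truncations in a pseudorandom round. A $40L$-th moment bound gives $Z^\circ\in[1/2,2]$ outside probability $N^{-10}$. By Cauchy--Schwarz, discarding this event and the failure of Proposition~\ref{prop:transfer}(b) changes the first two expectations by $O(N^{-4})$.

Let $W_k$ be the product of the weights $Z^\circ$ of the rounds before round $k$. Set it to zero once the state is not live or some weight is outside $[1/2,2]$. Then $\E W_k\le1+o(1)$ and $\E W_k^2\le C(K)$.

Setting the weight to zero when $\Phi>1$ can only increase $W(1-\Phi)$. Doing so when $\Psi>1$ costs $o(1)$ in total, by \eqref{eq:psi} and Cauchy--Schwarz. Summing \eqref{eq:round}, we obtain
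\[
\E W_{\rm end}\ge\E W_{\rm end}(1-\Phi_{\rm end})\ge1-\tfrac1{10}-\tfrac1{10}-o(1).
\]
Hence $\mathbb P(W_{\rm end}>0)\ge(\E W_{\rm end})^2/\E W_{\rm end}^2\ge c$.
\end{proof}

\subsection{Closing the graph}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
A live state at the end of the first stage has $a_2\le b_0/50$ and $\sqrt{n_*}\,|a_1|\le(2w_*/K)^{1/2}$. For the second stage put
\[
b=b_0(n/n_*)^{0.9},\qquad \nu^2=2nb,\qquad Y_1=\sqrt{n_*}\,a_1,\qquad Y_2=a_2/b .
\]
Let $\Phi$ be the sum of the four squares. It starts below $1/10$. The bound $\Phi\le2$ implies $\tr R^2\le\nu^2$ and \eqref{eq:implies}, and $\omega=\sqrt{2b}$.

Apply Lemma~\ref{lem:trace} with $f_2=\nu/\sqrt n$, and use $|a_3|\le\nu a_2$. The drifts of $Y_1$ and $Y_2$ are
\[
a_2Y_1+O\big(b\sqrt{n_*/n}\big)\qquad\text{and}\qquad (a_2-0.1)Y_2+O(\sqrt b).
\]
The variance rates are bounded by the squares of the $O$-terms. The constants here do not depend on $b_0$.

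The $\tO$-terms contribute $N^{1/1000}$ times $\sqrt{n_*}/n$ and $(nb)^{-1/2}$. These are at most $N^{-1/100}$, as are the increments, because $n\ge N^{0.39}$. Since $b\sqrt{n_*/n}=b_0(n/n_*)^{0.4}$, the total expected increase of $\Phi$ is $O(\sqrt{b_0})$. By Proposition~\ref{prop:transfer} this also holds for pseudorandom rounds. The maximal inequality and \eqref{eq:psi} show that the state stays live with conditional probability at least $1/2$.

At the end, $n=N^{0.4+o(1)}$ and $\tr R^2\le nb=N^{0.16+o(1)}$. Let $S$ be the final matching and put $Y=R^2$. Then
\[
\|RSR\|_F^2=\sum_{a,c}Y_{ac}Y_{S(a)S(c)} .
\]
For a uniform matching, the terms with $c=a$ or $c=S(a)$ have total mean $O((\tr Y)^2/n)$. For the other terms, $Y\one=0$ gives a conditional mean of $O(\tr Y/n^2)$ for $Y_{S(a)S(c)}$, while $\sum|Y_{ac}|\le n\tr Y$. Thus
\[
\E\|RSR\|_F^2=O\big((\tr Y)^2/n\big)=o(1).
\]
This polynomial has bounded degree, so the same holds for the pseudorandom matching. With $E=S-J_O$ we have $(ER)^2=E\,RSR$. So with probability $1-o(1)$, both matrices $ER_\alpha$ have spectral radius less than $1$. Lemma~\ref{lem:glue} with $O'=\emptyset$ finishes the proof.
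\end{proof}

\section{Polylogarithmic time algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The seed has three parts.

The first part determines $G_0$, $G_1$ and $G_2$, which have polylogarithmic size and are written out in full. We sample $G_0$ from the configuration model. It is simple with probability at least $c$, and it is uniform conditionally on being simple. If it is not simple, we substitute a fixed simple $d$-regular graph. The uniform choices can be made from $M^{O(1)}$ bits, up to total variation distance $o(1)$.

The second part gives one permutation from Theorem~\ref{thm:knr} for each edge of $G_2$. These determine $G_3$.

The third part gives one such permutation for each of the $O(L^{11})$ rounds, and one for the final matching. In a round on stubs labeled $1,\dots,n$, the surviving stub $\pi(t)$ receives the label $t-2h$. The numbers $n$ and $h$ of each round depend only on $N_0$.

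A neighbor along an edge of $G_3$ is found by evaluating one permutation or its inverse. To find the partner of a stub, follow its label through the rounds until it is matched. Then take its partner and undo the relabelings. This takes $O(L^{11})$ evaluations.

The graph is simple, since the stubs of $G_3$ lie on distinct nonadjacent vertices. By Propositions~\ref{prop:start} and~\ref{prop:bound}, it has the required spectrum with probability at least $c$. The parameters $\kappa_0$, $z$ and the weights occur only in the analysis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Fixing a good seed gives the circuits. A seed is good exactly when the integer matrix $4qNI-NA^2+d^2\one\one^T$ is positive definite. This can be read from its characteristic polynomial, which is computable in polylogarithmic space \cite{Ber}. So we may test the seeds in turn. The bipartite graphs are the bipartite double covers of the graphs for $\lceil N_0/2\rceil$.
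\end{proof}

\section{Appendix: Tools from probability and path counting}

We use four known results.

\begin{thm}[\cite{HMY1,HMY2}]\label{thm:hmy}
Fix $d\ge3$ and $a>0$. Let $\lambda_1\ge\dots\ge\lambda_M$ be the eigenvalues of a uniformly random simple $d$-regular graph. With probability $1-o(1)$, every $\lambda_i$ with $i\ge2$ is within $M^{-2/3+a}$ of the corresponding quantile of the Kesten--McKay law. For some $c_d>0$, both $c_dM^{2/3}(\lambda_2-2\sqrt q)$ and $c_dM^{2/3}(-\lambda_M-2\sqrt q)$ converge in law to the Tracy--Widom$_1$ distribution. This distribution is continuous and gives mass greater than $0.8$ to the negative half-line.
\end{thm}

The next statement is a special case of the effective strong convergence theorem of \cite{CGTV} for polynomials with matrix coefficients.

\begin{thm}[\cite{CGTV}]\label{thm:cgtv}
Take a connected graph on $M$ vertices with degrees at most $d$, and a real diagonal matrix $D$ with entries bounded by $2d$. In a uniformly random lift of degree $m$, the norm of $\pm A+D$ on new functions exceeds its norm on the universal cover by $\epsilon\in(0,1)$ with probability at most $C(M/\epsilon)^C/m$.
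\end{thm}

\begin{thm}[\cite{KNR,Kas}; see \cite{MOP}]\label{thm:knr}
For all $n,k,\delta$ there is a $(k,\delta)$-uniform permutation of $n$ points such that its seed length, and the time needed to evaluate it or its inverse, are polynomial in $k$, $\log n$ and $\log(1/\delta)$.
\end{thm}

\begin{thm}[\cite{Fre}]\label{thm:freed}
Suppose that an adapted real sequence has increments of size at most $b$. Suppose that the positive parts of their conditional means sum to at most $m$, and that their conditional second moments sum to at most $v$. Then, with probability at least $1-e^{-t}$, the sequence never exceeds its initial value by more than $m+C(\sqrt{vt}+bt)$.
\end{thm}

It remains to prove the path count used in Section~\ref{sec:start}. Give a tuple of paths of total length $\ell$ the weight $\bar u^{\,\ell}$, where $\bar u=u(1-\eta)^{-1/2}$.

\begin{lemma}\label{lem:paths}
With probability at least $1/2$, the graph $G_2$ has the following properties. All paths here have length at most $M^4$.
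\begin{enumerate}
\item[(a)] For each $j\le2L$, the doubled $j$-tuples of paths have total weight at most $M^{Cj}$.
\item[(b)] The doubled $2L$-tuples in which all paths join the same two stubs have total weight at most $M^C(Cu^{g/4})^{2L}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r=\lfloor\frac18\log_dM_2\rfloor$. Exploring a ball of radius $r$ meets two cycles with probability $O(d^{4r}/M_2^2)$. So, with probability $1-o(1)$, every such ball contains at most one cycle. Two vertices are then joined by at most two paths of each length $\ell\le r$. We bound the expected weights on this event.

Let $\Gamma$ be the union of a doubled $j$-tuple. It has at most $M^6$ vertices. Cut a long path in $\Gamma$ into pieces of length at most $r$. For large $C_2$, this shows that two vertices of $\Gamma$ are joined by at most $2(2M^6)^{\ell/r}\le2u^{-\ell/2}$ paths of length $\ell$. The paths in $\Gamma$ between two given vertices therefore have total weight $O(1)$. Those of length at least $g$ have total weight $O(u^{g/4})$.

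Cut $\Gamma$ at the endpoints of the paths and at its vertices of degree at least $3$. This divides it into $s$ \emph{segments}, and each path is a concatenation of whole segments. Let $\chi$ be the cycle rank of $\Gamma$ and let $k\le j$ be its number of components. Counting degrees gives $s\le3\chi+4j$. In case (b) we have $k=1$ and $s\le3\chi+1$.

Call the first two traversals of each segment \emph{early}. Their total weight is $(q(1-\eta))^{-|E(\Gamma)|}$. There are $M^{Cs}$ choices for the incidences and lengths of the segments. By \eqref{eq:kill}, there are at most $M^{Cs}(q(1-\eta))^{|E(\Gamma)|}$ choices for their projections to $G_1$. Each choice has at most
\[
M_2^{|V(\Gamma)|}(M_2-M^6)^{-|E(\Gamma)|}\le2M_2^{k-\chi}
\]
lifts to $G_2$ in expectation.

Now fix $\Gamma$. There are $M^{Cs}$ ways to order and orient the early traversals and assign them to paths. The endpoints of the paths can be chosen in $M^{Cj}$ ways, or in $M^C$ ways in case (b). What remains consists of at most $2s+j$ paths in $\Gamma$ with known endpoints, each contributing weight $O(1)$. The expected weight in (a) is thus at most
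\[
\sum_{k\le j}\sum_{\chi\ge0}M_2^{k-\chi}M^{C(\chi+j)} .
\]
The constant $C$ here is independent of $C_2$. So the series converges for large $C_2$, and its sum is at most $M^{C'j}$.

In case (b), all but at most $2s$ of the paths contain no early traversal. Each of these has length at least $g$ and contributes weight $O(u^{g/4})$. Since $u^{-g/4}\le M$, the expected weight is at most
\[
(Cu^{g/4})^{2L}\sum_{\chi\ge0}M_2^{1-\chi}M^{C(\chi+1)} .
\]
Markov's inequality and a union bound over $j$ complete the proof.
\end{proof}

\end{document}
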